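# Kinetic limits in the absence of single scattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle in dimension $d\ge2$ in a rapidly mixing random potential of strength $\lambda\ll1$ whose power spectrum vanishes on a ball. We show that, at momenta for which single scattering is impossible, its Wigner function converges on the time scale $\lambda^{-4}$ to the solution of a linear Boltzmann equation. The collision kernel is the power spectrum of the second Born amplitude.

We also show that the collision rate is positive at almost every momentum for every non-zero medium, Gaussian or not, and we obtain the corresponding limit for the Helmholtz equation. Such "stealthy hyperuniform" media are therefore not transparent: their mean free path is of order exactly $\lambda^{-4}$.

**Contents.** 1 Introduction · 2 The effective medium · 3 Main estimates · 4 Convergence

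## 1 Introduction

Waves in a random medium of strength $\lambda\ll1$ are described at times of order $\lambda^{-2}$ by a linear Boltzmann equation. For the Schrödinger equation this was proved by Spohn [Spo77] for short kinetic times and by Erdős and Yau [EY00] for all kinetic times. Later work gave convergence in probability [Che06], lattice waves [LS07], and diffusion on longer time scales [ESY08, Her24, BDH25]. In these results the rate of jumps from $p$ to $p'$ is given by the power spectrum $S(p'-p)$ of the medium, restricted to the energy shell.

This rate can vanish identically. A medium is called *stealthy hyperuniform* if $S(q)=0$ for $|q|\le K$, and a wave with $|p|<K/2$ then sees no collisions on the scale $\lambda^{-2}$. Leseur, Pierrat and Carminati [LPC16] proposed using this to make dense disordered materials transparent, and estimated the residual scattering diagrammatically. See [CCFF26] for a recent experiment. The strong-contrast expansion of Torquato and Kim, truncated at second order, predicts perfect transparency in this window [TK21]. For layered and transversely isotropic media this persists at third order [KT24].

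These works leave open what happens at the next order, see the discussion in [YVT26]. In one dimension, formal perturbation theory produces attenuation at fourth or higher order [Tes02, V+25, YVT26], so the exponent $4$ is the natural guess. For $d\ge2$ we know of no derivation of a transport equation in the window, and of no proof that scattering occurs at that order.

In this article we settle both questions for weak, rapidly mixing scalar media, in every dimension $d\ge2$.

### 1.1 The Schrödinger equation

Let $\omega$ be a Gaussian white noise on $\mathbf R^d$, a stationary marked Poisson process, or a finite independent family of these. Write $\mathcal F_U$ for the $\sigma$-algebra generated by its restriction to $U$. Let $V(x)$ be a fixed real measurable function of the translate of $\omega$ by $x$. We assume the following.

* **(A1)** $V(0)$ is centred and has moments of all orders.
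* **(A2)** $\mathbf E|V(0)-\mathbf E(V(0)\,|\,\mathcal F_{B(0,\ell)})|^2=O(\ell^{-N})$ as $\ell\to\infty$, for every $N$.
* **(A3)** The Fourier transform $S$ of $\mathcal C(x)=\mathbf EV(x)V(0)$ vanishes for $|q|\le K$.

No continuity of $V$ is required. Examples are obtained by convolving white noise, a Poisson process, or any field satisfying (A1)–(A2) with a real Schwartz function whose Fourier transform vanishes on $\{|q|\le K\}$.

Set $h_0(p)=|p|^2/2$, $D=-i\nabla$ and
$$H_\lambda=h_0(D)+\lambda V .$$
By (A1), $V\mathbf 1_{|V(x)|>1+|x|}$ almost surely lies in every $L^r(\mathbf R^d)$ with $r<\infty$. Hence $H_\lambda$ is essentially self-adjoint on $C_c^\infty$ by the Faris–Lavine theorem [RS75, Thm X.38 and its corollary].

Let $\mathfrak B=\{0<|p|<K/2\}$. Given $p$ with $|p|<K/2$, choose $K'\in(2|p|,K)$ and a smooth $\zeta$ equal to $0$ for $|q|\le K'$ and to $1$ for $|q|\ge K$. Define
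$$\gamma_p(q)=\frac1{h_0(p+q)-h_0(p)},\qquad \hat\kappa_p=\zeta\gamma_p,\qquad Y_p=V\cdot(\kappa_p*V).$$
By (A3), $Y_p$ does not depend on $\zeta$. Our collision kernel is its power spectrum,
$$\sigma(p,p')=\int\operatorname{Cov}\big(Y_p(x),Y_p(0)\big)\,e^{-i(p'-p)\cdot x}\,dx\ \ge0, \tag{1.1}$$
where the second argument of a covariance is conjugated. Throughout, momentum integrals include a factor $(2\pi)^{-d}$. We set
$$Qa(p)=2\pi\int\sigma(p,p')\big(a(p')-a(p)\big)\,\delta\big(h_0(p')-h_0(p)\big)\,dp',$$
$$\nu(p)=2\pi\int\sigma(p,p')\,\delta\big(h_0(p')-h_0(p)\big)\,dp',\qquad \mathcal L=p\cdot\nabla_X+Q .$$
Thus $\mathcal L$ generates a velocity jump process on $\mathbf R^d\times\mathfrak B$ with jump rate $\nu$. For a function $a(X,p)$, write $\operatorname{Op}(a)=a(\lambda^4x,D)$.

**Theorem 1.1.** *Let $d\ge2$ and assume (A1)–(A3). Let $f_\lambda\in L^2(\mathbf R^d)$ be deterministic unit vectors and $\mu_0$ a probability measure on $\mathbf R^d\times\mathfrak B$ such that $\langle f_\lambda,\operatorname{Op}(a)f_\lambda\rangle\to\int a\,d\mu_0$ as $\lambda\to0$, for all $a\in C_c^\infty(\mathbf R^d\times\mathfrak B)$. Set $\psi_T=\exp(-i\lambda^{-4}TH_\lambda)f_\lambda$. Then, for every such $a$ and every $T_0>0$,*
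$$\sup_{0\le T\le T_0}\Big|\langle\psi_T,\operatorname{Op}(a)\psi_T\rangle-\int e^{T\mathcal L}a\,d\mu_0\Big|\to0\quad\text{in probability.}$$

The kernel (1.1) involves the four-point function of $V$. One might therefore hope to cancel it by a suitable choice of non-Gaussian medium. This is impossible.

**Theorem 1.2.** *Let $d\ge2$ and let $V\not\equiv0$ satisfy (A1)–(A3). Then $\nu>0$ on $\mathfrak B$ outside the zero set of a non-trivial real analytic function. If $V$ is Gaussian, then $\nu>0$ on all of $\mathfrak B$ and*
$$\sigma(p,p+k)=\frac12\int S(q)S(k-q)\big(\gamma_p(q)+\gamma_p(k-q)\big)^2\,dq. \tag{1.2}$$

### 1.2 Monochromatic waves

Up to a factor $-2$, the Helmholtz operator $\Delta+k^2(1+\lambda V')$ equals $H_\lambda-E$ with $E=k^2/2$ and $V=-EV'$. The next result therefore covers classical scalar waves of fixed frequency in a weakly absorbing medium.

**Theorem 1.3.** *Let $d\ge2$ and assume (A1)–(A3). Fix $E\in(0,K^2/8)$, $s>0$ and $f$ with $\hat f\in C_c^\infty(\mathfrak B)$. Set*
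$$u=(H_\lambda-E-i\lambda^4s/2)^{-1}f,\qquad\beta(dp)=2\pi\,\delta(h_0(p)-E)\,|\hat f(p)|^2dp.$$
*Then, for $a\in C_c^\infty(\mathbf R^d\times\mathfrak B)$, one has the limits in probability*
$$\lambda^4\langle u,\operatorname{Op}(a)u\rangle\to\int\big((s-\mathcal L)^{-1}a\big)(0,p)\,\beta(dp),$$
$$\lambda^4\|u\|^2\to\int\frac{d\beta}{s},\qquad \lambda^4\|\mathbf Eu\|^2\to\int\frac{d\beta}{s+\nu}.$$

The coherent wave $\mathbf Eu$ thus loses energy at the additional rate $\lambda^4\nu(p)$, which corresponds to a mean free path $\lambda^{-4}|p|/\nu(p)$.

**Remark 1.4.** Assumption (A2) forces $S$ to be smooth, so media whose spectrum jumps at $|q|=K$ are not covered. We make no claim about fixed $\lambda$ or about times much longer than $\lambda^{-4}$.

The mechanism is that $V$ can only send a wave far from its energy shell, from where a second interaction may bring it back. We eliminate the intermediate state by a truncated version of the smooth Feshbach map [BCFS03]. This leaves a new medium of strength $\lambda^2$ which is non-local, non-Gaussian and energy dependent, so that the kinetic limit theorems quoted above do not apply to it. Treating a quadratic functional of a degenerate noise as a noise in its own right, while applying concentration inequalities to the underlying one, is a technique used for the KPZ equation in [Hai24].

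To control the resolvent of the new medium we follow the strategy of Black, Drogin and Hernández [BDH25] for the Gaussian Anderson model. It combines a square root cancellation in operator norm, dispersive bounds, concentration and a self-consistent equation. We replace Gaussian integration by parts with a cavity argument of the kind familiar from random matrix theory. We then close the transport equation by a commutator identity, and remove the time average inherent in resolvent methods by a short time estimate.

### 1.3 Notations

We write $\|\cdot\|$ for the norm in $L^2(\mathbf R^d)$ and for operator norms, and $\|\cdot\|_r$ for the norm in $L^r(\mathbf P)$. Scalar products are antilinear in the first argument, and $\langle x\rangle=(1+|x|^2)^{1/2}$. A dyadic decomposition gives the standard implication
$$|\partial^\alpha F(q)|\lesssim\langle q\rangle^{-2-|\alpha|}\ \text{ for }|\alpha|\le N+d+1\quad\Longrightarrow\quad\int\langle x\rangle^N|\check F(x)|\,dx\lesssim1. \tag{1.3}$$

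For a small $c_0>0$ depending only on $d$, we set
$$\varepsilon=\lambda^2,\qquad R=\varepsilon^{-c_0},\qquad\eta=R^{3d+6}\varepsilon^2,\qquad L=\varepsilon^{-100}.$$
We always take $\lambda$ small. For deterministic $Y$, we write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X\|_r\lesssim R^CY$ for all $r<\infty$, with $C$ depending only on $d$. Implicit constants may depend on $r$, $c_0$, $V$ and on fixed cutoffs and test functions. This notation is used finitely many times, so we can choose $c_0$ such that every $R^C$ that occurs is at most $\lambda^{-1/4}$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\lambda^N)$ for every $N$. If $X\prec Y$, then $|X|\le R^{C+1}Y$ w.o.p. We also have
$$\theta_k\prec Y\ \text{ uniformly in }k\in\mathbf Z^d\quad\Longrightarrow\quad\theta_*:=\sup_k|\theta_k|\,\langle k/L\rangle^{-1}\prec Y. \tag{1.4}$$
Indeed, $\mathbf E\theta_*^r\lesssim L^d(R^CY)^r$ for $r>d$, and $L^{d/r}\le R$ for large $r$.

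Let $\square_k=R(k+[0,1)^d)$. Distances in $\mathbf Z^d$ are taken in the supremum norm, and $\mathbf 1_k$ is the indicator of $\bigcup_{|j-k|\le5}\square_j$. Put $[v]_r=(\sum_k\|\mathbf 1_kv\|^r)^{1/r}$. We call $v$ *localised* if $\|\langle x\rangle v\|\le\varepsilon^{-40}$. For localised $v,v'$, our choice of $L$ gives
$$\begin{aligned}\sum_k|\theta_k|\,\|\mathbf 1_kv\|\|\mathbf 1_kv'\|&\lesssim\theta_*(1+\|v\|)(1+\|v'\|),\\ \sum_k|\theta_k|^2\|\mathbf 1_kv\|^2\|\mathbf 1_kv'\|^2&\lesssim\theta_*^2\big(1+[v]_4[v']_4\big)^2.\end{aligned} \tag{1.5}$$
Finally, $\mathcal X=\{f:\|f\|\le1,\ \|\langle x\rangle f\|\le\varepsilon^{-20}\}$.

## 2 The effective medium

Fix $I=[E_1,E_2]\subset(0,K^2/8)$ and a radial $\chi\in C_c^\infty(\{|p|<K/2\})$ with values in $[0,1]$, equal to $1$ near $\{h_0\le E_2\}$. We also write $\chi$ for $\chi(D)$. The objects below depend on an energy $E\in I$, and all bounds are uniform in $E$.

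### 2.1 Elimination of single scattering

Set
$$\Gamma=\frac{1-\chi^2}{h_0-E}(D),\qquad\mathcal V=\lambda V\sum_{j=0}^3(-\lambda\Gamma V)^j .$$
The kernel of $\chi V\chi$ is the integral of $V$ against a function with Fourier support in $\{|q|<K\}$, so it vanishes by (A3). Hence
$$\chi\mathcal V\chi=\varepsilon Z,\qquad Z=Z_0+\lambda Z_1,\qquad Z_0=-\chi V\Gamma V\chi .$$
The kernels of $Z_0$ and $Z_1$ are real, symmetric and stationary. For all $r$ and $N$,
$$\|Z_i(x,y)\|_r\lesssim\langle x-y\rangle^{-N},\qquad\big\|Z_i(x,y)-\mathbf E\big(Z_i(x,y)\,|\,\mathcal F_{B(\frac{x+y}2,\ell)}\big)\big\|_r\lesssim\ell^{-N}. \tag{2.1}$$
The first bound follows from Hölder's inequality and (1.3). For the second we may assume $|x-y|\le\ell/2$. Restrict all integration variables to $B(\frac{x+y}2,\frac\ell2)$ and replace each $V(x')$ by its conditional expectation given $\mathcal F_{B(x',\ell/2)}$. Both steps cost $O(\ell^{-N})$, since (A2) holds in every $L^r$ by interpolation. The same bounds hold for all derivatives in $E$.

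In particular $\mathbf EZ=m(D)$, where $m$ is real and bounded together with all its derivatives in $(p,E)$. We set $h=h_E=h_0+\varepsilon m$.

We next truncate the fluctuating part. Let $\tilde Z(x,y)$ be the conditional expectation of $Z(x,y)$ given $\mathcal F_{B((x+y)/2,R)}$. Let $W(x,y)$ be the centred version of $\tilde Z(x,y)\mathbf 1_{|\tilde Z(x,y)|\le R}\mathbf 1_{|x-y|\le R}$. This kernel is still real, symmetric and stationary. By (2.1) and Markov's inequality, $\mathcal E=Z-m(D)-W$ satisfies
$$\|\mathcal E(x,y)\|_r\lesssim\varepsilon^N\langle x-y\rangle^{-N}\quad\text{for all }r,N. \tag{2.2}$$

Write $W=\sum_kW_k$ with $W_k(x,y)=W(x,y)\mathbf 1_{(x+y)/2\in\square_k}$. Each $W_k$ is centred. It is supported in the cells $\square_j$ with $|j-k|\le1$ and depends only on the noise there. Deterministically, $\|W\|+\|W_k\|_{\rm HS}\lesssim R^{d+1}$.

The effective Hamiltonian is $H=h(D)+\varepsilon W$. We study $G=G(z)=(H-z)^{-1}$ for $z$ in
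$$\mathcal Z=\{z:\operatorname{Im}z\ge\varepsilon^2/R,\ |z-E|\le R\eta\}.$$
For $\Lambda\subset\mathbf Z^d$, let $G^\Lambda$ be the resolvent with $W$ replaced by $W^\Lambda=\sum_{k\in\Lambda}W_k$. All these resolvents and their adjoints satisfy
$$\|(h_0(D)-E)Gv\|\lesssim\|v\|+\varepsilon R^{d+1}\|Gv\|,\qquad\|\langle x\rangle Gv\|\le\varepsilon^{-5}\|\langle x\rangle v\|. \tag{2.3}$$
The first bound is immediate from the equation. The second follows from the first, from $x_jG=Gx_j+G[H,x_j]G$, and from $\|[H,x_j]v\|\lesssim\|\langle D\rangle v\|$.

**Lemma 2.1.** *There is a random variable $\Xi_E\prec1$ such that, for all $z\in\mathcal Z$ and all $f\in\mathcal X$ with $\chi f=f$, the vectors $u=(H_\lambda-z)^{-1}f$ and $w=G(z)f$ satisfy*
$$\|u-w\|\le\Xi_E\,(1+\lambda\|w\|).$$

*Proof.* Suppose that the kernel of an operator $B$ satisfies the first bound in (2.1). The blocks $\mathbf 1_{\square_{k+n}}B\mathbf 1_{\square_k}$ then have Hilbert–Schmidt norm $\prec\langle n\rangle^{-d-1}$. Applying (1.4) for each $n$ and summing gives $\|B\langle x/L\rangle^{-1}\|\prec1$. By (2.3), it follows that $\|Bw\|\le\Xi(1+\|w\|)$ with $\Xi\prec1$ independent of $f$ and $z$. This applies to $(\Gamma V)^j\chi$ and $V(\Gamma V)^j\chi$ for $j\le4$, and to $\varepsilon^{-N}\mathcal E$.

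Set $\tilde u=(1-\Gamma\mathcal V)\chi w$. We have
$$(h_0(D)-E)\Gamma=1-\chi^2,\qquad\lambda V(1-\Gamma\mathcal V)=\mathcal V+\lambda^5V(\Gamma V)^4.$$
Therefore $(H_\lambda-E)\tilde u=\chi(h_0(D)-E+\varepsilon Z)w+\lambda^5V(\Gamma V)^4\chi w$, which can be rewritten as
$$(H_\lambda-z)\tilde u=f+(z-E)\Gamma\mathcal V\chi w+\varepsilon\chi\mathcal Ew+\lambda^5V(\Gamma V)^4\chi w .$$
All terms lie in $L^2$, so $\tilde u$ is in the domain of $H_\lambda$ by essential self-adjointness.

Now $|z-E|/\operatorname{Im}z\prec1$, $\lambda^5/\operatorname{Im}z\prec\lambda$, and $\mathcal V$ carries a factor $\lambda$. Hence both $u-\tilde u$ and $\tilde u-\chi w$ satisfy the claimed bound. So does $(1-\chi)w$, by (2.3) and $1-\chi\lesssim|h_0-E|$. ∎

### 2.2 The collision kernel

With $e_p(x)=e^{ip\cdot x}$, define
$$\sigma_E(p,p')=\int\operatorname{Cov}\big((Z_0e_p)(x),(Z_0e_p)(0)\big)e^{-ip'\cdot x}dx .$$
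By (2.1) the covariance decays rapidly. Hence $\sigma_E\ge0$ is smooth in $(E,p,p')$. It vanishes unless $p,p'\in\operatorname{supp}\chi$.

If $h_0(p)=E$, then $\chi(p+q)=0$ for $|q|\ge K$, so $Z_0e_p=-\chi(e_pY_p)$. Thus $\sigma_E(p,p')=\sigma(p,p')$ when $h_0(p)=h_0(p')=E$. It follows that the self-energy
$$\Sigma_E(p)=\int\frac{\sigma_E(p,p')}{h_0(p')-E-i0}\,dp'$$
is smooth in $(E,p)$, that $\operatorname{Im}\Sigma_E\ge0$, and that $2\operatorname{Im}\Sigma_E=\nu$ on $\{h_0=E\}$.

Let $G_0=(h_0(D)-E-i0)^{-1}$. Its convolution kernel is locally integrable and bounded at infinity. For a convolution operator $\Phi$ we interpret $\mathbf E[W\Phi W]$ as $\sum_{|j-k|\le2}\mathbf E[W_k\Phi W_j]$, since the other terms vanish by independence.

**Lemma 2.2.** *Let $b=1$, or let $\int\langle x\rangle^{d+1}|\check b|\,dx\lesssim1$. Then $\mathbf E[Wb(D)G_0W]$ is a Fourier multiplier with symbol*
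$$\int\frac{\sigma_E(p,p')\,b(p')}{h_0(p')-E-i0}\,dp'+O(\lambda),$$
*uniformly in $p$. The same holds for $G_0^*$, with $+i0$.*

*Proof.* By stationarity and symmetry of $W$, the symbol of $\mathbf E[W\Phi W]$ is
$$\int\Phi(-x)\operatorname{Cov}\big((We_p)(x),(We_p)(0)\big)\,dx.$$
The covariance vanishes for $|x|>3R$. By (2.1) and (2.2), it differs from the one built from $Z_0$ by $O(\lambda\langle x\rangle^{-d-1})$. It remains to note that $\int|\Phi(x)|\langle x\rangle^{-d-1}dx\lesssim1$ for $\Phi=b(D)G_0$ and for $\Phi=b(D)G_0^*$. ∎

*Proof of Theorem 1.2.* Since $\sigma$ is continuous and the energy shell has positive dimension, $\sigma(p,p)>0$ implies $\nu(p)>0$. In the Gaussian case (1.2) is Wick's formula. It gives $\sigma(p,p)>0$ because $S$ is even and $\gamma_p>0$ on its support.

In general, for $\kappa\in L^1(\mathbf R^d)$, let $\mathfrak q(\kappa)\ge0$ be the power spectrum at the origin of $V\cdot(\kappa*V)$. Then $\sigma(p,p)=\mathfrak q(\kappa_p)$. Any four points of diameter $\ell$ split into two groups at distance at least $\ell/3$. By (A2), the fourth cumulant of $V$ therefore decays faster than any power of the diameter. This gives
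$$\mathfrak q(\kappa)=\iint\kappa(y)\overline{\kappa(y')}\Big((\mathcal C*\mathcal C)(y-y')+(\mathcal C*\mathcal C)(y+y')+O\big(\langle y\rangle^{-1}\langle y'\rangle^{-1}\big)\Big)dy\,dy'.$$
So $\mathfrak q$ is a continuous non-negative form on $L^1$, and its null set $\mathcal N$ is a closed subspace. Moreover $\mathfrak q(\kappa(\cdot-y))\to\int S^2|\hat\kappa|^2dq$ as $|y|\to\infty$. Since $S\not\equiv0$, we conclude that $\mathcal N\ne L^1$.

By (1.3), applied also for slightly complex $p$, the map $p\mapsto\kappa_p\in L^1$ is analytic on $\{|p|<K'/2\}$. As $K'<K$ is arbitrary, $\sigma(p,p)$ is real analytic on $\{|p|<K/2\}$. Suppose that it vanishes identically. Then all derivatives of $\kappa_p$ at $p=0$ lie in $\mathcal N$. Since
$$\gamma_p(q)=\sum_{n\ge0}(-p\cdot q)^n\big(2/|q|^2\big)^{n+1},$$
the space $\mathcal N$ contains the inverse Fourier transform of
$$\zeta(q)\,|q|^{-2}F(q/|q|^2) \tag{2.4}$$
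for every polynomial $F$.

By (1.3), this element of $L^1$ depends continuously on $F\in C^{d+1}(\bar B(0,1/K'))$. It therefore lies in $\mathcal N$ for every smooth $F$. If $\hat\kappa\in C_c^\infty$, then $\zeta\hat\kappa$ is of the form (2.4), while the multiplier $(1-\zeta)\hat\kappa$ annihilates $V$. Hence $\kappa\in\mathcal N$. Such $\kappa$ are dense in $L^1$, contradicting $\mathcal N\ne L^1$. ∎

## 3 Main estimates

The aim of this section is to show that $G$ is close to $G_0$ on regions of size $R$, even though $\operatorname{Im}z$ is as small as the collision rate. All bounds are uniform in $z\in\mathcal Z$.

### 3.1 A priori bounds

Set
$$P=|h(D)-E-i\eta|^{-1/2},\qquad n(f)=1+\|Pf\|.$$
Since $\partial_E(h_E-E)=-1+O(\varepsilon)$, we have
$$\int_In(f)^2\,dE\lesssim|\log\varepsilon|\qquad\text{for }\|f\|\le1. \tag{3.1}$$

The Stein–Tomas theorem [Ste93, Ch. IX] states that, for a compact hypersurface with non-vanishing Gaussian curvature, the Fourier extension operator maps $L^2$ of the surface to $L^r(\mathbf R^d)$ for $r\ge2(d+1)/(d-1)$. The constant is stable under small smooth perturbations of the surface.

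We apply it with $r=6$ to the level sets of $h$, which are such perturbations of spheres. By the coarea formula and Cauchy–Schwarz, $\|v\|_{L^6}\lesssim\alpha^{1/2}\|v\|$ whenever $\hat v$ is supported in $\{|h-E|\le\alpha\}$ with $\alpha\le E_1/2$. Also $[v]_6\lesssim R^{d/3}\|v\|_{L^6}$ by Hölder's inequality. Summing over dyadic $\alpha\ge\eta$, and using $[v]_6\lesssim\|v\|$ for the remaining frequencies, we obtain
$$[Pv]_6\le R^{d/2}\|v\|,\qquad\text{and in particular}\qquad\|P\mathbf 1_k\|\le R^{d/2}. \tag{3.2}$$

**Proposition 3.1.** *Uniformly in $\Lambda\subset\mathbf Z^d$, the following holds w.o.p. For each $z\in\mathcal Z$ there is an operator $\mathcal K$ with $\|\mathcal K\|\lesssim R^{3d+9}$ such that, for all localised $v$,*
$$\|G^\Lambda(z)v-P\mathcal KPv\|\le\varepsilon^{10},$$
*and likewise for the adjoints. Furthermore, for $z'=E+i\eta$,*
$$\|G^\Lambda(z')v-(h(D)-z')^{-1}v\|\le2R^{-1}\eta^{-1/2}n(v). \tag{3.3}$$

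*Proof.* By the resolvent identity and (2.3), removing from $\Lambda$ all $k$ with $|k|>L$ changes $G^\Lambda v$ by at most $\varepsilon^{10}$. We may thus assume $|\Lambda|\lesssim L^d$.

Let $X_k=PW_kP$. By (3.2), $X_k^2\lesssim R^{3d+2}P\mathbf 1_kP$. Hence
$$\Big\|\sum_{k\in\Lambda}X_k^2\Big\|\lesssim R^{3d+2}\eta^{-1}=R^{-4}\varepsilon^{-2},\qquad\operatorname{tr}\sum_{k\in\Lambda}X_k^2\lesssim L^dR^{2d+2}\eta^{-2}.$$
The non-commutative Khintchine inequality [LP86], combined with symmetrisation, states that independent centred self-adjoint operators satisfy $\mathbf E\operatorname{tr}(\sum X_k)^{2n}\le C_n\mathbf E\operatorname{tr}(\sum X_k^2)^n$. We apply it to each class of $k$ modulo $3$ and take $n$ large. It follows that $\varepsilon\|PW^\Lambda P\|\le R^{-1}$ w.o.p.

Write $(h(D)-z')^{-1}=P\mathcal K_0P$ with $\mathcal K_0$ unitary. On the above event, the Neumann series gives $G^\Lambda(z')=P\mathcal K'P$ with $\|\mathcal K'-\mathcal K_0\|\le2/R$. This proves (3.3). For general $z$, insert this representation into
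$$G^\Lambda(z)=G^\Lambda(z')+(z-z')G^\Lambda(z')\big(1+(z-z')G^\Lambda(z)\big)G^\Lambda(z'),$$
and use $\|P\|^2\le\eta^{-1}$ and $\|G^\Lambda(z)\|\le R\varepsilon^{-2}$. ∎

On the exceptional event the relevant norms are at most a fixed power of $\varepsilon^{-1}$. Consequently, if $v$ is localised, possibly random, and $\|Pv\|\prec n$ for some $n\ge1$, then
$$\|Gv\|\prec\varepsilon^{-1}n,\qquad[Gv]_6\prec n,\qquad[Gv]_4\prec\varepsilon^{-1/4}n. \tag{3.4}$$
The last bound follows from the first two by interpolation. Taking $v=\mathbf 1_0v$ in the proposition and translating, we also obtain
$$\|\mathbf 1_kG^\Lambda\mathbf 1_k\|\prec1,\qquad\|G^\Lambda\mathbf 1_k\|\prec\varepsilon^{-1}. \tag{3.5}$$
The same bounds hold for the adjoints.

### 3.2 Concentration

We use the Efron–Stein inequality in $L^r$ [BBLM05, Thm 2]. Let $X$ be a function of independent variables, let $X_k'$ be obtained by resampling the $k$th one, and let $\mathbf E'$ average over the new sample. Then, for $r\ge2$,
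$$\|X-\mathbf EX\|_r\le C_r\Big\|\Big(\sum_k\mathbf E'|X-X_k'|^2\Big)^{1/2}\Big\|_r. \tag{3.6}$$
This extends to countably many variables by martingale convergence. Our variables are the restrictions of $\omega$ to the cells $\square_k$.

**Proposition 3.2.** *Let $f,f'\in\mathcal X$ be deterministic. Let $A$ be a deterministic operator such that $A$, $\langle x\rangle A\langle x\rangle^{-1}$ and $\langle x\rangle A^*\langle x\rangle^{-1}$ have norm $O(1)$. For $z_1,z_2\in\mathcal Z$, set $G_i=G(z_i)$ and $X=\langle G_1f,AG_2f\rangle$. Then*
$$\langle f,(G-\mathbf EG)f'\rangle\prec\lambda\,n(f)n(f'),\qquad\varepsilon^2(X-\mathbf EX)\prec\lambda\,n(f)^2.$$

*Proof.* Resampling $\square_k$ changes $W$ by an operator $U=\mathbf 1_kU\mathbf 1_k$ with $\|U\|\prec1$. The new resolvent is
$$G'=G+G\mathcal T_kG,\qquad\mathcal T_k=-\varepsilon U+\varepsilon^2UG'U .$$
Since $G'$ has the law of $G$, (3.5) gives $\|\mathcal T_k\|\prec\varepsilon$. The change in $\langle f,Gf'\rangle$ is at most $\|\mathcal T_k\|\|\mathbf 1_kG^*f\|\|\mathbf 1_kGf'\|$. By (3.6), (1.5) and (3.4), the fluctuation is $\prec\varepsilon\cdot\varepsilon^{-1/2}n(f)n(f')$, which is the first claim.

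Now set $w_i=G_if$. By (3.5), the change in $X$ is at most
$$\varepsilon\theta_k\big(\|\mathbf 1_kw_1\|\|\mathbf 1_kG_1^*Aw_2\|+\|\mathbf 1_kw_2\|\|\mathbf 1_kG_2^*A^*w_1\|\big)+\theta_k\|\mathbf 1_kw_1\|\|\mathbf 1_kw_2\|,$$
with $\theta_k\prec1$. All these vectors are localised by (2.3).

We have $\|PAw_2\|\lesssim\eta^{-1/2}\|w_2\|\prec\varepsilon^{-2}n(f)$. Hence (3.4) gives $[G_1^*Aw_2]_4\prec\varepsilon^{-9/4}n(f)$, and similarly for $G_2^*A^*w_1$. It follows as before that
$$X-\mathbf EX\prec\big(\varepsilon^{1-1/4-9/4}+\varepsilon^{-1/2}\big)n(f)^2\lesssim\lambda\varepsilon^{-2}n(f)^2.\qquad∎$$

### 3.3 A substitute for integration by parts

We say that a deterministic convolution operator $\Phi$ *approximates $G$ locally* if $\langle f,(G-\Phi)f'\rangle\prec\lambda$, uniformly over deterministic unit vectors with $f=\mathbf 1_0f$ and $f'=\mathbf 1_0f'$. By stationarity the same then holds with $\mathbf 1_k$, and $\|\mathbf 1_k\Phi\mathbf 1_k\|\prec1$ by (3.5). Proposition 3.2 and (3.2) show that $\mathbf EG$ approximates $G$ locally. Write $U_k=\sum_{|j-k|\le2}W_j$.

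**Lemma 3.3.** *Let $\Phi_i$ approximate $G_i=G(z_i)$ locally. Let $B_k=\mathbf 1_kB_k\mathbf 1_k$ be a centred function of $W_k$ with $\|B_k\|_{\rm HS}\lesssim R^{d+1}$. Then*
$$\mathbf E[B_kG_2]=-\varepsilon\,\mathbf E\big[\big(\mathbf E[B_k\Phi_2U_k]+\Theta_k\big)G_2\big],$$
$$\mathbf E[G_1^*B_kG_2]=-\varepsilon\,\mathbf E\big[G_1^*\big(\mathbf E[B_k\Phi_2U_k+U_k\Phi_1^*B_k]+\Theta_k\big)G_2\big],$$
*where in each line $\Theta_k=\mathbf 1_k\Theta_k\mathbf 1_k$ is a random operator with $\|\Theta_k\|\prec\lambda$.*

*Proof.* We prove the second identity. The first follows by omitting all factors with index $1$.

Let $\hat G_i$ be the resolvent with the $W_j$, $|j-k|\le2$, removed. It is independent of $B_k$ and satisfies $\hat G_i=(1+\varepsilon\hat G_iU_k)G_i$. Inserting this into $\mathbf E[\hat G_1^*B_k\hat G_2]=0$ gives
$$\mathbf E[G_1^*B_kG_2]=-\varepsilon\,\mathbf E\big[G_1^*\big(B_k\hat G_2U_k+U_k\hat G_1^*B_k+\varepsilon U_k\hat G_1^*B_k\hat G_2U_k\big)G_2\big]. \tag{3.7}$$
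The last term in the bracket has norm $\prec\varepsilon$ by (3.5).

Let $\tilde G_i$ be the resolvent with the $W_j$, $|j-k|\le4$, removed. It is independent of $(B_k,U_k)$. By the resolvent identity and (3.5), the operators $G_i$, $\hat G_i$ and $\tilde G_i$ differ by $O_\prec(\varepsilon)$ once multiplied by $\mathbf 1_k$ on both sides. In particular the matrix elements of $\mathbf 1_k(\tilde G_2-\Phi_2)\mathbf 1_k$ between deterministic unit vectors are $\prec\lambda$.

Condition on $(B_k,U_k)$, expand the Hilbert–Schmidt norm in an orthonormal basis, and apply Minkowski's inequality. This yields $\|B_k(\tilde G_2-\Phi_2)U_k\|_{\rm HS}\prec\lambda$, and similarly for the term with index $1$. The bracket in (3.7) is therefore $N_k+O_\prec(\lambda)$, where $N_k=B_k\Phi_2U_k+U_k\Phi_1^*B_k$.

Finally, $N_k-\mathbf EN_k$ is centred, independent of $(\tilde G_1,\tilde G_2)$, and of norm $\prec1$. Identity (3.7) thus holds for it, with $\tilde G_i$ in place of $\hat G_i$ and $\sum_{|j-k|\le4}W_j$ in place of $U_k$. This shows that replacing $N_k$ by $\mathbf EN_k$ only adds to $\Theta_k$ a term of norm $\prec\varepsilon$. ∎

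### 3.4 The mean resolvent

**Lemma 3.4.** *Let $F$ be a complex $C^1$ function on $[-y_1,y_2]$, where $y_1,y_2$ range over a compact subset of $(0,\infty)$. Suppose that $\|F-y\|_{C^1}\le\alpha$ with $\alpha$ small, that $|F|\ge\varepsilon^3$, and that $F$ avoids the positive imaginary axis. Then*
$$\int\frac{dy}{|F|}\lesssim|\log\varepsilon|,\qquad\Big|\int\frac{\varphi\,dy}F-\int\frac{\varphi\,dy}{y-i0}\Big|\lesssim\alpha|\log\varepsilon|\,\|\varphi\|_{C^1}.$$

*Proof.* The first bound holds because $\operatorname{Re}F'\ge1/2$. For the second, write
$$\frac\varphi F=\varphi(0)\frac{F'}F+\frac{\varphi-\varphi(0)}y+O\Big(\frac{\alpha\|\varphi\|_{C^1}}{|F|}\Big).$$
Using the logarithm with its cut on the positive imaginary axis, $\int F'/F=\log(y_2/y_1)+i\pi+O(\alpha)$. ∎

By stationarity, $\mathbf EG(z)=g(D)$ for a function $g$ with $|g|\le1/\operatorname{Im}z$ and $\operatorname{Im}g\ge0$.

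**Proposition 3.5.** *The operator $G_0$ approximates $G$ locally. Moreover,*
$$\int g\varphi\,dp=\int\frac{\varphi\,dp}{h_0-E-i0}+O_\prec\big(\lambda(\|\varphi\|_{C^1}+\|\varphi\|_{L^1})\big), \tag{3.8}$$
$$\big\|(h-z-\varepsilon^2\Sigma_E)\,g-1\big\|_{L^\infty}\prec\lambda. \tag{3.9}$$

*Proof.* Let $\Phi$ approximate $G$ locally. Take expectations in $(h(D)-z)G+\varepsilon WG=1$ and apply Lemma 3.3 with $B_k=W_k$. This gives
$$\big(h(D)-z-\varepsilon^2\mathbf E[W\Phi W]\big)\,\mathbf EG=1+\varepsilon^2\sum_k\mathbf E[\Theta_kG]=1+O_\prec(\lambda) \tag{3.10}$$
in operator norm. For the last step, note that for deterministic $v,v'$, Cauchy–Schwarz yields
$$\sum_k\mathbf E|\langle v,\Theta_kGv'\rangle|\lesssim\sup_k\big(\mathbf E\|\Theta_k\|^2\big)^{1/2}\,\frac{\|v\|\|v'\|}{\operatorname{Im}z}.$$

We first take $\Phi=\mathbf EG$. Then $\mathbf E[W\Phi W]$ is translation invariant, has norm $\prec1$ and has range $O(R)$. By Bernstein's inequality its symbol $\tilde\Sigma$ satisfies $\|\tilde\Sigma\|_{C^1}\prec1$.

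Set $F=h-z-\varepsilon^2\tilde\Sigma$, so that $Fg=1+O_\prec(\lambda)$ almost everywhere. The bounds on $g$ imply $|F|\ge\frac12\operatorname{Im}z$ and $\operatorname{Im}F\le\frac12|F|$. By continuity these inequalities hold everywhere.

On $\{|h_0-E|\le E_1/2\}$, use polar coordinates with radial variable $y=h_0-E$. Lemma 3.4 applies on every ray with $\alpha\prec\varepsilon$. Outside this set, $g=(h_0-E)^{-1}+O_\prec(\lambda)$ uniformly. This proves (3.8).

For unit vectors $f=\mathbf 1_0f$ and $f'=\mathbf 1_0f'$, the function $\varphi=\overline{\hat f}\,\hat f'$ has $\|\varphi\|_{C^1}+\|\varphi\|_{L^1}\prec1$. Hence (3.8) shows that $G_0$ approximates $G$ locally. We can now take $\Phi=G_0$ in (3.10), and Lemma 2.2 gives (3.9). ∎

## 4 Convergence

Fix $\xi\in\mathbf R^d$, $a\in C_c^\infty(\mathfrak B)$ and $s_0>0$. We first consider the test function $e^{i\xi\cdot X}a(p)$. Its quantisation is $Ma(D)$, where $M$ is multiplication by $e^{i\varepsilon^2\xi\cdot x}$. On such functions $\mathcal L$ acts as $\mathcal L_\xi=i\xi\cdot p+Q$. For complex $s$ with
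$$\operatorname{Re}s\ge s_0,\qquad|s|\le2R\eta/\varepsilon^2, \tag{4.1}$$
we set
$$b=(s-\mathcal L_\xi)^{-1}a,\qquad z_1=E+i\varepsilon^2\bar s/2,\qquad z_2=E+i\varepsilon^2s/2 .$$
Then $z_1,z_2\in\mathcal Z$. We write $u_i=(H_\lambda-z_i)^{-1}f$, $w_i=G(z_i)f$ and $g_i(D)=\mathbf EG(z_i)$.

The function $b$ is supported in a fixed compact annulus in $\mathfrak B$, and its derivatives are bounded uniformly in $s$. Indeed, on each sphere $(s-\mathcal L_\xi)^{-1}$ has norm at most $1/s_0$ in the supremum norm, and $\mathcal L_\xi$ depends smoothly on the radius. This controls radial derivatives. Angular derivatives are then controlled by the identity $(s-i\xi\cdot p+\nu)b=a+(Q+\nu)b$, because $Q+\nu$ has a smooth kernel.

### 4.1 Convergence at fixed energy

**Proposition 4.1.** *Let $A=Mb(D)$. Uniformly over (4.1) and over deterministic $f\in\mathcal X$ with $\chi f=f$,*
$$\varepsilon^2\langle u_1,Ma(D)u_2\rangle=i\langle g_1(D)f,Af\rangle-i\langle f,Ag_2(D)f\rangle+O_\prec\big(\lambda n(f)^2\big).$$

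*Proof.* For an operator $B$, set $\langle\!\langle B\rangle\!\rangle=\varepsilon^2\mathbf E\langle w_1,Bw_2\rangle$. We write $\approx$ for equality up to $O_\prec(\lambda n(f)^2)$. By (3.4), $\langle\!\langle B\rangle\!\rangle\approx0$ whenever $\|B\|\prec\lambda$. By Lemma 2.1 and Proposition 3.2, the left-hand side of the claim is $\approx\langle\!\langle Ma(D)\rangle\!\rangle$.

Since $Hw_i=f+z_iw_i$ and $i(\bar z_1-z_2)=\varepsilon^2s$, we have the exact identity
$$\langle\!\langle sA-i\varepsilon^{-2}[H,A]\rangle\!\rangle=i\langle g_1(D)f,Af\rangle-i\langle f,Ag_2(D)f\rangle .$$
Also $h(D)M=Mh(D+\varepsilon^2\xi)$, so that $i\varepsilon^{-2}[h(D),A]=M(i\xi\cdot D)b(D)+O(\varepsilon)$ in norm. Since $(s-i\xi\cdot p-Q)b=a$, it remains to show that
$$\langle\!\langle i\varepsilon^{-1}[W,A]\rangle\!\rangle\approx\langle\!\langle M(Qb)(D)\rangle\!\rangle . \tag{4.2}$$

Define $b^R$ by smoothly cutting off $\check b$ to $B(0,R)$. Then $\|b-b^R\|_{C^1}\lesssim\varepsilon^N$ for every $N$, so we may replace $b$ by $b^R$ on the left of (4.2). Apply Lemma 3.3 with $B_k=i[W_k,Mb^R(D)]$ and $\Phi_1=\Phi_2=G_0$. By (1.5) and (3.4), $\sum_k\langle\!\langle\Theta_k\rangle\!\rangle\approx0$.

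On the support of $\mathbf 1_k$, the function $M$ is constant up to $O(\varepsilon^2R)$. We may therefore move $M$ to the left in each remaining term. The left-hand side of (4.2) is then $\approx\langle\!\langle MN\rangle\!\rangle$, where
$$N=-i\,\mathbf E\big[Wb^RG_0W-b^RWG_0W+WG_0^*Wb^R-WG_0^*b^RW\big]$$
and $b^R$ stands for $b^R(D)$. The symbol of $G_0-G_0^*$ is $2\pi i\,\delta(h_0-E)$. Lemma 2.2 thus shows that $N$ is a Fourier multiplier with symbol $Q_Eb+O(\lambda)$, where
$$Q_Eb(p)=2\pi\int\sigma_E(p,p')\big(b(p')-b(p)\big)\,\delta(h_0(p')-E)\,dp'.$$

The functions $Q_Eb$ and $Qb$ are bounded, Lipschitz, and agree on $\{h_0=E\}$. Their difference is therefore $O(|h_0-E|)$. By (2.3) and (3.4), $\|(h_0(D)-E)w_2\|\prec n(f)$. The difference thus contributes $O_\prec(\varepsilon n(f)^2)$, which proves (4.2). ∎

*Proof of Theorem 1.3.* Normalise $f$ and choose $I$ containing $E$ and $h_0(\operatorname{supp}\hat f)$. Since $\hat f$ is bounded, $n(f)\prec1$. Here $s$ is real, so $z_1=z_2$ and we drop the indices. We have $\varepsilon^2\|w\|^2=\frac2s\operatorname{Im}\langle f,Gf\rangle$. Lemma 2.1, Proposition 3.2 and (3.8) therefore give $\varepsilon^2\|u\|^2\to s^{-1}\int d\beta$ in $L^1(\mathbf P)$.

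Proposition 4.1 and (3.8) give $\varepsilon^2\langle u,Ma(D)u\rangle\to\int b\,d\beta$ in $L^1(\mathbf P)$. A general test function is a superposition of functions $e^{i\xi\cdot X}\hat a(\xi,p)$, with $\sup_p|\hat a(\xi,p)|$ integrable in $\xi$. The first limit of the theorem follows by dominated convergence.

Finally, Lemma 2.1 and (3.9) give
$$\varepsilon^2\|\mathbf Eu\|^2=\int\frac{\varepsilon^2|\hat f|^2}{|F|^2}\,dp+o(1),\qquad F=h-E-\varepsilon^2\big(\tfrac{is}2+\Sigma_E\big).$$
Work on a fixed ray, in the variable $y=h_0-E$. The real part of $F$ has derivative $1+O(\varepsilon)$ and vanishes at some $y=O(\varepsilon)$. Furthermore $-2\varepsilon^{-2}\operatorname{Im}F$ is at least $s$ and equals $s+\nu+O(|y|)$, with $\nu$ evaluated at $y=0$. Hence $\varepsilon^2|F|^{-2}dy$ converges to $2\pi(s+\nu)^{-1}\delta(y)\,dy$, as required. ∎

### 4.2 From resolvents to dynamics

For a compact annulus $\mathcal A\subset\mathfrak B$ centred at the origin, let $\mathcal X(\mathcal A)$ consist of those $f\in\mathcal X$ with $\operatorname{supp}\hat f\subset\mathcal A$. In the next two lemmas we choose $I$ so that its interior contains $h_0(\mathcal A)$. We will use the identity
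$$\operatorname{Im}z\int_{\mathbf R}\|(B-z)^{-1}f\|^2\,d\operatorname{Re}z=\pi\|f\|^2, \tag{4.3}$$
which holds for every self-adjoint $B$ by the spectral theorem.

**Lemma 4.2.** *Let $f\in\mathcal X(\mathcal A)$ be deterministic, $\psi_T=\exp(-i\varepsilon^{-2}TH_\lambda)f$ and $J(T)=\langle\psi_T,Ma(D)\psi_T\rangle$. Uniformly over (4.1),*
$$\varepsilon^2\int_{\mathbf R\setminus I}\|u_i\|^2dE\prec\lambda,\qquad\int_0^\infty e^{-sT}J(T)\,dT=\langle f,Mb(D)f\rangle+O_\prec(\lambda).$$

*Proof.* For $p\in\mathcal A$, apply Lemma 3.4 to $F=h_E(p)-z_i-\varepsilon^2\Sigma_E(p)$ as a function of $y=h_0(p)-E$, now with $p$ fixed. This is allowed because $\operatorname{Im}F\le-\operatorname{Im}z_i$. Together with (3.9), it gives
$$\int_Ig_i(p)\,dE=i\pi+\rho(p)+O_\prec(\lambda),\qquad\rho=\log\frac{h_0-E_1}{E_2-h_0}. \tag{4.4}$$

Since $\operatorname{Im}z_i\,\|w_i\|^2=\operatorname{Im}\langle f,w_i\rangle$, Lemma 2.1 and Proposition 3.2 yield
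$$\operatorname{Im}z_i\,\|u_i\|^2=\operatorname{Im}\langle f,g_i(D)f\rangle+O_\prec(\lambda n(f)^2).$$
By (3.1) and (4.4), the integral of this over $I$ is $\pi\|f\|^2+O_\prec(\lambda)$. Comparing with (4.3) proves the first claim.

By Plancherel's theorem,
$$\int_0^\infty e^{-sT}J(T)\,dT=\frac{\varepsilon^2}{2\pi}\int_{\mathbf R}\langle u_1,Ma(D)u_2\rangle\,dE .$$
The first claim allows us to restrict the integral to $I$. Proposition 4.1, (3.1) and (4.4) then show that this quantity equals
$$\langle f,Af\rangle+\frac i{2\pi}\langle f,[\rho(D),A]f\rangle+O_\prec(\lambda).$$
Here $\rho$ is extended from $\mathcal A$ to a bounded Lipschitz function, so the commutator has norm $O(\varepsilon^2)$. ∎

This determines $J$ up to very fast oscillations in time. The next lemma rules these out. It holds simultaneously for all $f$, so it can be applied to vectors that depend on the medium.

**Lemma 4.3.** *There is a deterministic real function $\varpi$, with Lipschitz constant $O(1)$, such that w.o.p.*
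$$\|e^{-itH_\lambda}f-e^{-it\varpi(D)}f\|\le R^{-1/3}$$
*for all $t\in[0,2/\eta]$ and all $f\in\mathcal X(\mathcal A)$ with $\|\langle x\rangle f\|\le\varepsilon^{-19}$.*

*Proof.* For $p\in\mathcal A$, let $\varpi(p)$ be the unique $E\in I$ with $h_E(p)=E$, and extend $\varpi$ to a Lipschitz function on $\mathbf R^d$. On $\mathcal A$ we have $h_E-E=(1+O(\varepsilon))(\varpi-E)$. With $z'=E+i\eta$, set $u=(H_\lambda-z')^{-1}f$ and $v=(\varpi(D)-z')^{-1}f$.

Call $E\in I$ good if (3.3) holds for $\Lambda=\mathbf Z^d$ and $\Xi_E\le\lambda^{-1/2}$. By Fubini's theorem and Markov's inequality, the other energies have total measure at most $\varepsilon^{10}$ w.o.p. For those we use $\|u-v\|\le2/\eta$. For good $E$ and every $f\in\mathcal X(\mathcal A)$, Lemma 2.1 and (3.3) give $\|u-v\|\lesssim R^{-1}\eta^{-1/2}n(f)$. By (3.1),
$$\eta\int_I\|u-v\|^2dE\lesssim R^{-2}|\log\varepsilon|.$$
Both $u$ and $v$ satisfy (4.3), and $\int_{\mathbf R\setminus I}\|v\|^2dE\lesssim1$. It follows that $\eta\int_{\mathbf R}\|u-v\|^2dE\lesssim R^{-1}|\log\varepsilon|$.

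Write $\mathcal D_t=e^{-itH_\lambda}-e^{-it\varpi(D)}$. By Plancherel's theorem, we have shown that w.o.p.
$$\eta\int_0^{3/\eta}\|\mathcal D_tf\|^2dt\lesssim R^{-1}|\log\varepsilon|\qquad\text{for all }f\in\mathcal X(\mathcal A).$$
For $f$ and $t$ as in the statement, $e^{-it\varpi(D)}f$ also lies in $\mathcal X(\mathcal A)$, and
$$e^{-it'H_\lambda}\mathcal D_tf=\mathcal D_{t+t'}f-\mathcal D_{t'}e^{-it\varpi(D)}f .$$
The norm of the left-hand side does not depend on $t'$. Averaging over $t'\in[0,1/\eta]$ concludes the proof. ∎

### 4.3 Convergence to the Boltzmann equation

*Proof of Theorem 1.1.* We first localise the initial condition. Let $\varphi_0\in C_c^\infty(\mathfrak B)$ and $\vartheta_0\in C_c^\infty(\mathbf R^d)$ take values in $[0,1]$, and set $f=\varphi_0(D)\vartheta_0(\varepsilon^2x)f_\lambda$. By the semiclassical calculus, $f$ has limiting Wigner measure $\tilde\mu_0=(\varphi_0\vartheta_0)^2\mu_0$, and $\|f-f_\lambda\|^2\to\int(1-\varphi_0\vartheta_0)^2d\mu_0$. This limit can be made arbitrarily small, so by unitarity it suffices to prove the claim for $f$ and $\tilde\mu_0$.

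We then have $f\in\mathcal X(\mathcal A)$ for some $\mathcal A$, and $\|\langle\varepsilon^2x\rangle f\|\lesssim1$. Choose $I$ as in Section 4.2 and take $s_0=1$. By Fourier inversion in $X$ and dominated convergence, it is enough to treat the function $J$ of Lemma 4.2.

We claim that, with probability tending to $1$, $J$ oscillates by $O(R^{-1/3})$ on every subinterval of $[0,T_0+1]$ of length $\tau=\varepsilon^2/\eta$. Take $\varphi\in C_c^\infty(\mathfrak B)$ equal to $1$ near $h_0^{-1}(I)$ and $\vartheta\in C_c^\infty(\mathbf R^d)$ equal to $1$ near the origin, both with values in $[0,1]$. Set $\Pi=\varphi(D)\vartheta(\varepsilon^{18}x)$. For $s=1$ and $E\in I$, (2.3) and (3.4) give
$$\|(1-\Pi)w_2\|\lesssim\|(h_0(D)-E)w_2\|+\varepsilon^{18}\|\langle x\rangle w_2\|\prec n(f).$$
Combining this with Plancherel's theorem, Lemma 2.1, (3.1) and the first bound of Lemma 4.2, we obtain
$$\int_0^\infty e^{-T}\|(1-\Pi)\psi_T\|^2dT\prec\lambda .$$

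With probability tending to $1$, every subinterval of $[0,T_0+1]$ of length $\tau$ therefore contains a time $T'$ with $\|(1-\Pi)\psi_{T'}\|\le R^{-1}$. The time $T'=0$ also has this property. Apply Lemma 4.3 to $\Pi\psi_{T'}$, with an annulus containing $\operatorname{supp}\varphi$. Since $\|[e^{-it\varpi(D)},M]\|\lesssim\varepsilon^2t$, we get $|J(T)-J(T')|\lesssim R^{-1/3}$ for $T\in[T',T'+2\tau]$. This proves the claim.

Now set
$$J_0(T)=\langle f,M(e^{T\mathcal L_\xi}a)(D)f\rangle,\qquad\Psi(T)=\mathbf 1_{T\ge0}\,e^{-T}\big(J(T)-J_0(T)\big).$$
The function $J_0$ is bounded and Lipschitz uniformly in $\lambda$, and $\Psi(0)=0$. So $\Psi$ is bounded and satisfies the same oscillation bound as $J$, on all of $(-\infty,T_0+1]$. The Laplace transform of $J_0$ is $\langle f,Mb(D)f\rangle$. Lemma 4.2 with $s=1+iy$ therefore gives $\hat\Psi(y)\prec\lambda$ for $|y|\le R/\tau$.

Let $\phi$ be a Schwartz function on $\mathbf R$ with integral $1$ and $\operatorname{supp}\hat\phi\subset[-1,1]$, and set $\phi_\lambda(T)=(R/\tau)\phi(RT/\tau)$. Fourier inversion gives $\sup|\Psi*\phi_\lambda|\prec\lambda$. The oscillation bound gives $|\Psi-\Psi*\phi_\lambda|\lesssim R^{-1/3}$ on $[0,T_0]$, with probability tending to $1$. Hence $\sup_{T\le T_0}|J-J_0|\to0$ in probability.

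Finally, since $\|\langle\varepsilon^2x\rangle f\|\lesssim1$ and $e^{T\mathcal L_\xi}a\in C_c^\infty(\mathfrak B)$, we have
$$J_0(T)\to\int e^{i\xi\cdot X}\big(e^{T\mathcal L_\xi}a\big)(p)\,\tilde\mu_0(dX,dp)$$
for every $T$. The Lipschitz bound on $J_0$ makes this convergence uniform on $[0,T_0]$. ∎

## References

[BBLM05] S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. *Ann. Probab.* **33** (2005), 514–560.

[BCFS03] V. Bach, T. Chen, J. Fröhlich and I. M. Sigal. Smooth Feshbach map and operator-theoretic renormalization group methods. *J. Funct. Anal.* **203** (2003), 44–92.

[BDH25] A. Black, R. Drogin and F. Hernández. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.

[CCFF26] A. Campaniello, R. Carminati, M. Filoche and E. Fort. Experimentally controlling scattering of water waves in correlated disorder. arXiv:2602.07067.

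[Che06] T. Chen. Convergence in higher mean of a random Schrödinger to a linear Boltzmann evolution. *Comm. Math. Phys.* **267** (2006), 355–392.

[ESY08] L. Erdős, M. Salmhofer and H.-T. Yau. Quantum diffusion of the random Schrödinger evolution in the scaling limit. *Acta Math.* **200** (2008), 211–277.

[EY00] L. Erdős and H.-T. Yau. Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation. *Comm. Pure Appl. Math.* **53** (2000), 667–735.

[Hai24] M. Hairer. Renormalisation in the presence of variance blowup. arXiv preprint (2024).

[Her24] F. Hernández. Quantum diffusion via an approximate semigroup property. *Probab. Math. Phys.* **5** (2024).

[KT24] J. Kim and S. Torquato. Extraordinary optical and transport properties of disordered stealthy hyperuniform two-phase media. arXiv:2401.08448.

[LP86] F. Lust-Piquard. Inégalités de Khintchine dans $C_p$ ($1<p<\infty$). *C. R. Acad. Sci. Paris Sér. I* **303** (1986), 289–292.

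[LPC16] O. Leseur, R. Pierrat and R. Carminati. High-density hyperuniform materials can be transparent. *Optica* **3** (2016), 763–767.

[LS07] J. Lukkarinen and H. Spohn. Kinetic limit for wave propagation in a random medium. *Arch. Ration. Mech. Anal.* **183** (2007), 93–162.

[RS75] M. Reed and B. Simon. *Methods of Modern Mathematical Physics II*. Academic Press, 1975.

[Spo77] H. Spohn. Derivation of the transport equation for electrons moving through random impurities. *J. Stat. Phys.* **17** (1977), 385–412.

[Ste93] E. M. Stein. *Harmonic Analysis*. Princeton University Press, 1993.

[Tes02] L. Tessieri. Delocalization phenomena in one-dimensional models with long-range correlated disorder: a perturbative approach. *J. Phys. A* **35** (2002), 9585–9600.

[TK21] S. Torquato and J. Kim. Nonlocal effective electromagnetic wave characteristics of composite media: beyond the quasistatic regime. *Phys. Rev. X* **11** (2021), 021002.

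[V+25] C. Vanoni, J. Karcher, M. C. Rechtsman, B. L. Altshuler, P. J. Steinhardt and S. Torquato. Effective delocalization in the one-dimensional Anderson model with stealthy disorder. arXiv:2509.13502.

[YVT26] S. Yuan, C. Vanoni and S. Torquato. Quantum transmission in 1D disordered stealthy hyperuniform Kronig–Penney-like models. arXiv:2610.02501.
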